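\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Nr}{\mathrm{Nr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Shb}{\overline{\mathrm{Sh}}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
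\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\bs}{\backslash}
\newcommand{\tH}{\widetilde{H}}

\begin{document}

\title[Homology of arithmetic simplicial complexes]
{On the $p$-primary homology of finite arithmetic simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider arithmetic groups which come from central division algebras over function fields of characteristic $p$ and act on the Bruhat-Tits building of $\PGL(n)$. Under a mild condition on the ramification of the algebra, we prove that in every degree below the dimension of the building their mod $p$ cohomology is that of their congruence completions. This determines the $p$-primary homology of the quotient complexes.
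\end{abstract}

\maketitle

\section{Introduction}

Papikian \cite{Pap} computed the Euler-Poincar\'e characteristic of the finite simplicial complexes attached to division algebras of prime degree over $\F_q(T)$. Together with the vanishing theorem of Garland and Casselman \cite{Gar}, \cite{Cas}, this gives their rational homology. Our aim is to compute the $p$-primary part of the integral homology, where $p$ is the characteristic.

Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\F_q$, and let $\infty$ be a place of degree one. Let $D$ be a central division algebra over $F$ of dimension $n^2$, $n\geq 3$, which is split at $\infty$. Choose a maximal $\cO_X$-order $\cD$ in $D$, and put $\La=\cD(X-\infty)$, $\G=\La^\times$. Then $\G$ acts with finite quotient on the building $\cB$ of $\PGL_n(F_\infty)$, which has dimension $n-1$. Let $R$ be the set of ramified places of $D$. We assume
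\begin{equation}\label{eqRam}
\sum_{x\in R}\{m\cdot\mathrm{inv}_x(D)\}>1\qquad\text{for }0<m<n,
\end{equation}
where $\{\cdot\}\in[0,1)$ is the fractional part. The sum is a positive integer, so only its least possible value is excluded. The condition holds, for instance, if $D$ stays a division algebra at more than $n$ places. It fails if $\#R\leq 3$.

Let $\G'\subset\G$ be a congruence subgroup, and let $\overline{\G'}$ be its completion in the congruence topology. Our main result (Theorem \ref{thmMain}) is that
$$
H^i_{\mathrm{cont}}(\overline{\G'},M)\longrightarrow H^i(\G',M)
$$
is bijective for $i\leq n-2$ and injective for $i=n-1$, for every finite $p$-primary $\overline{\G'}$-module $M$. There is no restriction on $q$ or on the level, and the range of degrees is optimal. Thus all $p$-torsion in the homology of $\G'\bs\cB$ is of local origin. For the complexes of \cite{Pap} satisfying (\ref{eqRam}), it follows that the mod $p$ Betti numbers in degrees $0<i<n-1$ are bounded independently of $D$, and that they vanish once $R$ contains a certain finite set of places (Corollary \ref{corMax}).

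In degree one such a statement is predicted by Serre's conjecture on the congruence subgroup problem; see \cite{PR}, \cite{Rap} for the difficulty of that problem for division algebras. In higher degrees it does not follow from the congruence subgroup property. The closest earlier results are those of Calegari and Emerton \cite{CE}, \cite{Cal}, who compare congruence subgroups of $\SL_n$ over number rings with their completions when $n$ is large relative to $i$. They use homological stability, which is not available for anisotropic groups.

The proof has three ingredients, all concerning the group $G=\SL_1(D)$. First, the local groups $G(F_x)$ have no continuous mod $p$ cohomology in positive degrees. Here we combine the use of Lang's theorem in \cite{BNP} with a derived form of van der Kallen's filtration \cite{vdK}, cf.\ \cite{FKMO}, \cite{SvdK}. Second, the discrete group $G(F)$ has no mod $p$ homology in positive degrees. This comes from applying Chevalley's theorem to the coefficients of the Godement-Jacquet zeta function \cite{GJ}. Third, the local groups act trivially on the cohomology at infinite level below the top degree. For this we prove a Lefschetz theorem for moduli of $\cD$-shtukas, using Lau's properness criterion \cite{Lau} and the reduction method of Deligne-Lusztig and He-Nie \cite{DL}, \cite{He}, \cite{HN}. Condition (\ref{eqRam}) is used only through Lau's criterion.

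\subsection*{Notation}

We keep the symbols introduced above, and also use the following.

\vspace{0.1in}

$k$ = an algebraic closure of $\F_q$.

$F_x$, $\cO_x$, $D_x$, $\cD_x$ = the completions at a place $x$.

$q_x$ = the order of the residue field of $\cO_x$.

$\Nr$ = the reduced norm; $G$ = its kernel, an algebraic group over $F$.

$\A_f$ = the ring of adeles away from $\infty$.

$K_x=G(F_x)\cap\cD_x$.

$\G(N)$ = the principal congruence subgroup of level $N$, a nonzero effective divisor on $X-\infty$.

\vspace{0.1in}

The map $\Nr:D^\times\to F^\times$ is onto, $G(F)$ is cocompact in the adelic points of $G$, and $G(F)$ is dense in $G(\A_f)$ by strong approximation. A subgroup of $D^\times$ which fixes a lattice at every place lies in a finite subring of $D$, hence in a finite field. So its order is prime to $p$. It follows that $\G(N)\subset G(F)$ acts freely on $\cB$. The cohomology of a topological group always means continuous cohomology.

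\section{The local groups}\label{SecLoc}

\subsection{Representations of parahoric groups}

Fix a place $x$, put $Q=q_x$, and write $F_x=\F_Q(\!(t)\!)$. Let $z\in\Gm$ act on $\SL_n(k(\!(t)\!))$ by the substitution $t\mapsto z^nt$ followed by conjugation by $\mathrm{diag}(z^{n-1},\dots,z,1)$. Let $\bS$ be the set of simple affine reflections. For $J\subsetneq\bS$, let $P_J$ be the semidirect product of the standard parahoric subgroup of type $J$ with $\Gm$. This is an affine group scheme over $k$. Put $I=P_\emptyset$.

Conjugation by $tE_{n,1}+\sum_{j<n}E_{j,j+1}$ commutes with $\Gm$, preserves $I$ and the diagonal torus $\bT$, and rotates $\bS$. Composing a suitable power of it with the $Q$-Frobenius, we get an endomorphism $\sigma$ of $\SL_n(k(\!(t)\!))\rtimes\Gm$ with fixed group $G(F_x)\rtimes\F_Q^\times$. The $\sigma$-stable $J$ index the faces of a chamber in the building of $G(F_x)$. The stabilizer of the face $J$ is $P_J^\sigma\cap G(F_x)$, and $J=\emptyset$ is the chamber itself.

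A \emph{weight} $\mu=(\bar\mu,\deg\mu)$ is a character of $\bT\times\Gm$. We regard it as a representation of $I$. Let $|\mu|$ be the Euclidean norm of $\bar\mu$. The simple affine roots $\alpha_s$ have degree one. Put $\mu_s=\langle\bar\mu,\alpha_s^\vee\rangle$, so that $\sum_s\mu_s=0$.

Let $\cC$ be the bounded derived category of finite-dimensional representations of $I$, with its dg structure. The normalized cobar complex of the unipotent radical shows that $\RHom(\mu,\nu)$ is finite-dimensional, that $\RHom(\mu,\mu)=k$, and that
\begin{equation}\label{eqExc}
\RHom(\mu,\nu)=0\quad\text{if }\mu\neq\nu\text{ and }\deg\mu\geq\deg\nu.
\end{equation}

We use the following standard facts; see \cite[II.4, II.5, II.14]{Jan}. Restriction identifies the derived category of $P_J$ with a full subcategory $\cC^J\subset\cC$. The inclusion has a right adjoint $\delta_J$, given by derived induction. The functor $\delta_J$ is a composite of functors $\delta_s$, $s\in J$. If $\mu_s\leq0$, then $\delta_s\mu$ is a module mapping onto $\mu$. The weights of the cohomology of $\delta_s\mu$ are
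\begin{equation}\label{eqWts}
\mu+j\alpha_s\ \ (0\leq j\leq-\mu_s)\ \text{ if }\mu_s\leq0,\qquad
\mu-j\alpha_s\ \ (0<j<\mu_s)\ \text{ if }\mu_s>0.
\end{equation}
So each of them, other than $\mu$, has either smaller norm than $\mu$, or equal norm and larger degree.

\begin{lem}\label{lemTriv}
If $|\mu|=|\nu|=0$ and $\mu\neq\nu$, then $\RHom(\mu,\nu)=0$.
\end{lem}
\begin{proof}
It is enough to show that the group scheme $\SL_n(k[\![t]\!])$ has no higher cohomology with coefficients in $k$. We may enlarge $k$ so that it contains an element $z\neq0$ of infinite order. The cobar complex is a sum $\bigoplus_{a\geq0}C_a$, where the substitution $\rho:t\mapsto zt$ acts on $C_a$ by $z^a$. The complex $C_0$ computes the cohomology of $\SL_n$, which is trivial.

Consider the ind-groups $L^\pm=\SL_n(k[t^{\pm1}])$. A function of weight $a$ on a power of $L^+$ depends only on $a$-jets. Hence $C_a$ is a direct summand of the cobar complex of $L^+$. The stack of $\SL_n$-bundles on $\mathbb{P}^1$ is the quotient of an affine Grassmannian by $L^+$, and also of an affine Grassmannian by $L^-$. The affine Grassmannian is the colimit of its Schubert varieties, and these have $\RG(\cO)=k$; see \cite{Fal}. So the cobar complexes of $L^+$ and $L^-$ both compute the cohomology of $\cO$ on this stack, compatibly with $\rho$. For $L^-$ all weights are $\leq0$, so $\rho-z^a$ is invertible when $a>0$. Thus $C_a$ is acyclic for $a>0$.
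\end{proof}

\subsection{Traces}

Let $U$ be the sum of the weights $(0,-e)$, $0\leq e<Q-1$. Its restriction to $\F_Q^\times$ is the regular representation. Put
$$
\sM(V,V')=\RHom(\sigma^*V,V'\otimes U).
$$
For a full subcategory $\cA\subset\cC$, let $\Tr(\cA)$ be its Hochschild complex with coefficients in $\sM$, i.e., the derived coend of $\sM$ over $\cA$. Its terms are
\begin{equation}\label{eqHH}
\sM(V_r,V_0)\otimes\RHom(V_0,V_1)\otimes\cdots\otimes\RHom(V_{r-1},V_r)[r],\qquad V_j\in\cA.
\end{equation}
By Morita invariance, one may restrict the $V_j$ to any set of generators of $\cA$.

\begin{lem}\label{lemLang}
For $\sigma$-stable $J$ we have $\Tr(\cC^J)\cong\RG(P_J^\sigma\cap G(F_x),k)$, compatibly with restriction.
\end{lem}
\begin{proof}
Write $P=P_J$. The derived coend of $V^\vee\boxtimes V$ is an ind-object of the derived category of $P\times P$. Matrix coefficients map it to $\cO(P)$. This map is an isomorphism, because the objects $V_1^\vee\boxtimes V_2$ generate, and applying $\RHom(V_1^\vee\boxtimes V_2,-)$ to either side gives $\RHom(V_2,V_1)$. Hence $\Tr(\cC^J)=\RG(P,\cO(P)\otimes U)$, where $P$ acts on itself by $\sigma$-conjugation. By Lang's theorem this action is transitive with stabilizer $P^\sigma$. Shapiro's lemma now gives $\RG(P^\sigma,U)=\RG(P^\sigma\cap G(F_x),k)$. Every step is natural in $P$.
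\end{proof}

For a set $\Sigma$ of weights, let $\cC_\Sigma$ consist of the complexes whose cohomology has all its weights in $\Sigma$. Put $\cC^J_\Sigma=\cC^J\cap\cC_\Sigma$. Let $E(\Sigma)$ be the total complex of the cellular cochains on the closed chamber with coefficients $J\mapsto\Tr(\cC_\Sigma^J)$.

\begin{defn}
A set $\Sigma$ is \emph{$J$-closed} if it contains the weights (\ref{eqWts}) for all $\mu\in\Sigma$ and $s\in J$. It is \emph{closed} if it is $\bS$-closed, its norms are bounded, and its degrees are bounded below.
\end{defn}

Norms can drop only finitely often. Hence every finite set lies in a closed set. For $J\neq\bS$, the $J$-closure of a finite set is finite. The building is contractible and the chamber is a fundamental domain, so Lemma \ref{lemLang} gives
\begin{equation}\label{eqColim}
\RG(G(F_x),k)=\varinjlim_{\Sigma\text{ closed}}E(\Sigma).
\end{equation}

\begin{lem}\label{lemHigh}
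If two closed sets $\Sigma'\subset\Sigma$ have the same elements of degree $\leq0$, then $E(\Sigma')\to E(\Sigma)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
The category $\cC_\Sigma^J$ is generated by the induced modules $\delta_J\mu$, where $\mu\in\Sigma$ and $\mu_s\leq0$ for $s\in J$. Indeed, such a module contains the simple module of lowest weight $\mu$, and its other factors have lowest weights of smaller norm. Take $V_j=\delta_J\mu^j$ in (\ref{eqHH}), and put $d_j=\deg\mu^j$. By adjunction and (\ref{eqExc}), the term is acyclic unless $Qd_r\leq d_0\leq\cdots\leq d_r$. These inequalities force all $d_j\leq0$.
\end{proof}

\begin{lem}\label{lemRemove}
Let $\Sigma$ be closed. Among its elements of maximal norm let $\lambda$ have minimal degree, and assume $|\lambda|>0$. Then $\Sigma'=\Sigma-\{\lambda\}$ is closed, and $E(\Sigma')\to E(\Sigma)$ is a quasi-isomorphism.
\end{lem}
\begin{proof}
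The first claim follows from (\ref{eqWts}). The set $J_0=\{s\mid\lambda_s\leq0\}$ is neither empty nor all of $\bS$. Again by (\ref{eqWts}),
\begin{equation}\label{eqKill}
\delta_s\cC_\Sigma\subset\cC_{\Sigma'}\quad\text{for }s\notin J_0.
\end{equation}
Let $\Omega\subset\Sigma$ be a finite $J_0$-closed set which contains all elements of $\Sigma$ of degree $\leq\deg\lambda$. Put $\Omega'=\Omega-\{\lambda\}$. Such sets exhaust $\Sigma$, so it suffices to treat $E(\Omega')\to E(\Omega)$. For $\sigma$-stable $J$, let $Y_J$ be the cone of $\Tr(\cC^J_{\Omega'})\to\Tr(\cC^J_\Omega)$. If $J\not\subset J_0$, the two categories coincide by (\ref{eqKill}), and $Y_J=0$.

By (\ref{eqExc}), $\Omega$ is a finite exceptional collection. Mutation gives maps $\Delta\to\lambda\to\nabla$, with cones in $\cC_{\Omega'}$, such that
$$
\RHom(\Delta,\cC_{\Omega'})=0=\RHom(\cC_{\Omega'},\nabla),\qquad\RHom(\Delta,\Delta)=k.
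$$
The object $\nabla$ is built from $\lambda$ and weights of smaller degree. Hence we even have $\RHom(\cC_{\Sigma'},\nabla)=0$. For $s\notin J_0$, (\ref{eqKill}) gives $\RHom(\delta_s\nabla,\delta_s\nabla)=\RHom(\delta_s\nabla,\nabla)=0$. So $\delta_s\nabla=0$. For $s\in J_0$, the cone $C$ of $\delta_s\Delta\to\Delta$ lies in $\cC_{\Omega'}$, so $\RHom(\Delta,C)=0$. Also $\RHom(\delta_s\Delta,C)=0$ by adjunction. So $C=0$, and therefore $\Delta\in\cC^{J_0}$.

Now let $J\subset J_0$. For $V\in\cC_\Omega^J$, the cone of $\RHom(\Delta,V)\otimes\Delta\to V$ lies in $\cC^J_{\Omega'}$. Thus $\cC^J_\Omega$ is generated by $\cC^J_{\Omega'}$ and $\Delta$. In the normalized form of (\ref{eqHH}) the object $\Delta$ can occur only as $V_r$. Let $V$ be the fibre of $\Delta\to\nabla$. On $\cC^J_{\Omega'}$ the functor $\RHom(-,\Delta)$ is represented by $\delta_JV$. Hence $Y_J$ is the cone of $\sM(\Delta,\delta_JV)\to\sM(\Delta,\Delta)$. Since $\sigma^*\Delta\in\cC^J$, we may replace $\delta_JV$ by $V$. We find that $Y_J=\sM(\Delta,\nabla)$, compatibly for all $\sigma$-stable $J\subset J_0$.

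If $J_0$ is $\sigma$-stable, the coefficient system $Y$ is constant on the faces containing a fixed proper face of the chamber, and zero on the others. Its cochain complex is then acyclic. If $J_0$ is not $\sigma$-stable, then $\sigma^*\Delta\in\cC^{\{s\}}$ for some $s\notin J_0$. In this case $\sM(\Delta,\nabla)=\sM(\Delta,\delta_s\nabla)=0$.
\end{proof}

\begin{prop}\label{propLoc}
For every place $x$ and every $j>0$ we have $H^j(G(F_x),\F_p)=0$.
\end{prop}
\begin{proof}
Let $\Sigma$ be closed, with positive maximal norm. By Lemma \ref{lemRemove} we can remove, one at a time, its finitely many elements of that norm and of degree $\leq0$. By Lemma \ref{lemHigh} we can then remove all other elements of that norm. Repeating this, we reach a set of weights of norm zero without changing the cohomology of $E(\Sigma)$. For such a set $\cC^J_\Sigma$ does not depend on $J$. By Lemma \ref{lemTriv}, $E(\Sigma)=\bigoplus_{\mu\in\Sigma}\sM(\mu,\mu)$ is concentrated in degree zero. Now use (\ref{eqColim}).
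\end{proof}

\section{The group of rational points}

By a \emph{lattice} we mean here a nonzero coherent right $\cD$-submodule $\cE$ of the constant sheaf $D$. Writing $\cE_x=g_x\cD_x$, we define the divisor
$$
\nu(\cE)=-\sum_x\mathrm{ord}_x(\Nr\,g_x)\cdot x.
$$
If $\cE'\subset\cE$, the coefficient of $x$ in $\nu(\cE)-\nu(\cE')$ is the length of the $\cD_x$-module $\cE_x/\cE'_x$.

Let $C_j$ be the $\F_q$-vector space with basis the sequences of lattices $\epsilon=(\cE_0\subseteq\cdots\subseteq\cE_j)$, and give $C_\bullet$ the usual boundary. The poset of lattices is directed, and the stabilizers have order prime to $p$. Hence $C_\bullet$ is a projective resolution of $\F_q$ over $G(F)$. Its complex of coinvariants $\bar C_\bullet$ computes $H_*(G(F),\F_q)$. Write $\nu(\epsilon)=(\nu(\cE_a))_a$. For an effective divisor $\fd$, define $T_\fd(\epsilon)$ to be the sum of all $\epsilon'=(\cE'_0\subseteq\cdots\subseteq\cE'_j)$ such that
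$$
\cE'_a\subset\cE_a,\qquad\nu(\cE'_a)=\nu(\cE_a)-\fd\qquad(0\leq a\leq j).
$$

\begin{lem}\label{lemHecke}
$T_\fd$ is a chain map, and it induces the identity on $H_*(\bar C_\bullet)$.
\end{lem}
\begin{proof}
Let $M$ be a finitely generated $\cD_x$-module of length at least $b$, possibly infinite. The number of its submodules of colength $b$ is $\equiv1\pmod p$. This follows by induction, counting the pairs $M''\subset M'$ of colengths $b$ and $b-1$ in two ways: once one member is fixed, the other ranges over a nonempty finite projective space.

Now fix all members of $\epsilon'$ except $\cE'_a$. That member must lie between $\cE'_{a-1}$ and $\cE_a\cap\cE'_{a+1}$, with the obvious changes for $a=0,j$. We have
$$
\nu(\cE'_{a-1})\leq\nu(\cE_a)-\fd\leq\nu(\cE_a\cap\cE'_{a+1}).
$$
So the number of choices is $\equiv1\pmod p$. Thus $T_\fd$ commutes with all face maps and with the augmentation. It is equivariant, hence equivariantly homotopic to the identity.
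\end{proof}

\begin{prop}\label{propGlob}
For every $j>0$ we have $H_j(G(F),\F_p)=0$.
\end{prop}
\begin{proof}
Fix $m\geq0$, and put $A_m=H^0(X,\cO(nm\infty))$. If $\nu(\epsilon')=\nu(\epsilon)$, let
$$
V_m(\epsilon',\epsilon)=\{\psi\in D\mid\psi\cE'_a\subset\cE_a(m\infty)\text{ for all }a\}.
$$
By Riemann-Roch this $\F_q$-vector space has dimension at least $n^2m-c$, with $c$ independent of $m$. The norm is a polynomial map of degree $n$ from it to $A_m$. For $f\in A_m$, let $r_{\epsilon',\epsilon}(f)\in\F_q$ be the number of its elements of norm $f$. Define an endomorphism of $\bar C_j$ by
$$
\Phi_f(\epsilon)=\sum_{\epsilon'}\frac{r_{\epsilon',\epsilon}(f)}{\#G(F)_{\epsilon'}}\,\epsilon'.
$$
The sum is over the finitely many $G(F)$-orbits with $\nu(\epsilon')=\nu(\epsilon)$.

Suppose $f\neq0$. Choose $\gamma\in D^\times$ of norm $f$, and put $\fd=\mathrm{div}(f)+nm\infty$. Then $\Phi_f$ is $T_\fd$ followed by the automorphism $\cE\mapsto\gamma^{-1}\cE(m\infty)$ of $\bar C_\bullet$. By Lemma \ref{lemHecke} it is a quasi-isomorphism.

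As $D$ is a division algebra, $r_{\epsilon',\epsilon}(0)=1$. So $\Phi_0(\epsilon)$ depends only on $\nu(\epsilon)$, and not on $m$. For large $m$ we have $\sum_f\Phi_f(\epsilon)=0$, because $q$ divides $\#V_m(\epsilon',\epsilon)$. Hence $\Phi_0$ is also a chain map. It factors through the surjection $\nu$ onto the chain complex of the directed poset of divisors. Therefore $\Phi_0$ kills homology in positive degrees.

Next we bound the degree $d$ of $r=r_{\epsilon',\epsilon}$, written as a reduced polynomial in the $e=\dim A_m\leq nm+1$ coordinates of $f$. Take a monomial $\prod f_l^{a_l}$ of $r$ of degree $d$, and put $h=\prod f_l^{q-1-a_l}$. Then
$$
\sum_{\psi\in V_m(\epsilon',\epsilon)}h(\Nr\,\psi)=\sum_fh(f)r(f)\neq0.
$$
A polynomial of degree less than $(q-1)\dim V_m$ sums to zero over $V_m$. Hence $n((q-1)e-d)\geq(q-1)(n^2m-c)$, and so $d\leq(q-1)(1+c/n)$.

Let $z\in\bar C_j$ be a cycle, $j>0$. We have shown that $f\mapsto\Phi_f(z)-\Phi_0(z)$ is given by polynomials whose number and degrees are bounded independently of $m$. They vanish at $f=0$. For large $m$, Chevalley's theorem provides a common zero $f\neq0$. Then $\Phi_f(z)=\Phi_0(z)$ is a boundary, and hence so is $z$.
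\end{proof}

\section{$\cD$-shtukas}

Put
$$
\tH^i=\varinjlim_NH^i(\G(N),\F_p).
$$
The complexes $\G(N)\bs\cB$ are quotients of $G(F)\bs(\cB\times G(\A_f))$ by a cofinal family of compact open subgroups. So $\tH^i$ is a smooth representation of $G(\A_f)$. In this section we prove that the action is trivial for $i\leq n-2$. Schemes are over $k$, their cohomology is \'etale, and $\tau$ denotes pullback by $\mathrm{id}_X\times\mathrm{Frob}_q$ on $X\times_{\F_q}S$.

\subsection{Moduli spaces}

A \emph{$\cD$-bundle} over $S$ is a locally free right $\cD$-module of rank one on $X\times S$. A \emph{chain} is an increasing sequence $\cE_\bullet=(\cE_a)_{a\in\Z}$ of $\cD$-bundles, with $\cE_{a+n}=\cE_a(\infty)$ and with $\cE_a/\cE_{a-1}$ locally free of rank $n$ over $S$. It comes with a trivialization of the line bundle $\Nr(\cE_0)$ and a \emph{level structure}, i.e., a trivialization of norm one of $\cE_0$ along $N$. A \emph{modification} of chains is an isomorphism away from $\infty$ which respects these trivializations. By Morita equivalence, the modifications of a given chain are parametrized by the affine flag variety $\Fl$ of $\SL_n$. Each has a relative position in the affine Weyl group $W$.

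Let $\Sh(w_1,\dots,w_r)$ classify the sequences of $r$ modifications, of relative positions $w_1,\dots,w_r$, which lead from a chain $\cE_\bullet$ to ${}^\tau\cE_\bullet$. Define $\Shb(w_1,\dots,w_r)$ in the same way, with Schubert varieties in place of cells. These are separated Deligne-Mumford stacks, locally of finite type \cite{AH}. The stack $\Sh(w)$ is smooth of pure dimension $\ell(w)$, because Frobenius has zero differential; cf.\ \cite[I.2]{Laf}. The partial Frobenius morphisms permute $w_1,\dots,w_r$ cyclically and are universal homeomorphisms. We call $w$ \emph{proper} if $\Shb(w)$ is proper.

\begin{defn}
Let $\xi\in X(S)$, and identify $\xi$ with its graph. Let $\cE$ be a $\cD$-bundle whose norm is identified with a fixed line bundle on $X$. A $\cD$-linear map $\phi:{}^\tau\cE\to\cE(\xi)$ is \emph{small} if it has norm one and its restriction to $\xi$ has rank $\leq n$. We then call $(\cE,\phi)$ a \emph{small shtuka}.
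\end{defn}

Put $X_N=(X-R-N)\otimes k$. Consider triples $(\xi,\cE_\bullet,\phi)$, where $\xi\in X_N(S)$ and $\phi$ is an isomorphism from ${}^\tau\cE_\bullet$ to $\cE_\bullet$ away from $\xi$ and $\infty$, respecting the trivializations. Let $\cM_a$ be the stack of those triples for which $(\cE_a,\phi)$ is a small shtuka, and put $\cM=\bigcup_{a=0}^{n-1}\cM_a$.

\begin{lem}\label{lemProper}
$\cM\to X_N$ is proper.
\end{lem}
\begin{proof}
At a geometric point, $\phi$ is small if and only if its relative position at $\xi$ is at most $(1,0,\dots,0,-1)$. Lau's criterion \cite[Thm.~A]{Lau} says that the stack of $\cD$-shtukas of fixed degree with this bound is proper over $X-R$ when (\ref{eqRam}) holds. Fixing the norm and a level structure gives a finite \'etale morphism to that stack. Up to nilpotents, $\cM_a$ is a flag bundle over the result.
\end{proof}

The fibre $\cM_\infty$ is a finite union of strata $\Sh(w)$, with all $w$ proper. Only finitely many stacks will be needed below, each of finite type. So the vector bundles which occur lie in bounded families independent of $N$. We take $\deg N$ so large that
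\begin{equation}\label{eqN}
\text{a map between two of these bundles which vanishes along $N$ is zero.}
\end{equation}
In particular our stacks are algebraic spaces.

Let $Z_a\subset\cM_\infty$ be the locus where $\phi$ is an isomorphism ${}^\tau\cE_a\to\cE_a$, and let $Z=\bigcup Z_a$. This is the union of the $\Sh(w)$ for which $w$ omits some simple reflection. Its definition does not involve $\xi$, so $Z\times X_N\subset\cM$. For a simplex $\fs$ of $\cB$, let $\Fl_\fs\subset\Fl$ be the variety of lattice chains containing the lattices of $\fs$. It is a product of flag varieties, so $\RG(\Fl_\fs,\cO)=k$ and $\RG(\Fl_\fs,\F_p)=\F_p$.

\begin{lem}\label{lemZ}
$H^*(Z,\F_p)=H^*(\G(N),\F_p)$.
\end{lem}
\begin{proof}
On an intersection $Z_{a_0}\cap\cdots\cap Z_{a_j}$, the bundles $\cE_{a_0},\dots,\cE_{a_j}$ descend to $X$ over $\F_q$, while the rest of the chain is arbitrary. By strong approximation, this intersection is the disjoint union of the $\Fl_\fs$, where $\fs$ runs over the simplices of $\G(N)\bs\cB$ of type $\{a_0,\dots,a_j\}$. So the Mayer-Vietoris complex of the closed covering $(Z_a)$ is the cochain complex of $\G(N)\bs\cB$.
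\end{proof}

\subsection{A Lefschetz theorem}

Let $\pi:X\times S\to S$ be the projection, and put $\cL=\bigotimes_{a=1}^n(\det\mathrm{R}\pi_*\cE_a)^{-1}$.

\begin{lem}\label{lemAmple}
If $w$ is proper, then $\cL$ is ample on $\Shb(w)$.
\end{lem}
\begin{proof}
The determinant of $\cE_a$ along $\infty$ is trivial, so $\det\mathrm{R}\pi_*\cE_a$ depends only on $a$ modulo $n$. Take $n$ consecutive values of $a$ so large that each $\cE_a$ is generated by its sections and has no $H^1$ on the fibres of $\pi$. The level structure makes $W_a=\pi_*\cE_a$ a subbundle of a constant bundle. We get a morphism to a product of Grassmannians, under which the Pl\"ucker bundle pulls back to $\cL$. Suppose two $k$-points $\cE_\bullet,\cE'_\bullet$ have the same image. By (\ref{eqN}), the kernel of $W_a\otimes\cO\to\cE_a$ maps to zero in $\cE'_a$, and conversely. This gives isomorphisms $\cE_a\cong\cE'_a$ respecting the level structures. By (\ref{eqN}) again, they respect all the other data. So the morphism is injective on points, hence finite.
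\end{proof}

An element $y\in W$ is \emph{straight} if $\ell(y^m)=m\ell(y)$ for all $m\geq0$. The next argument is modelled on those for Deligne-Lusztig varieties, cf.\ \cite[\S9]{DL}, \cite{BR}.

\begin{lem}\label{lemAffine}
If $y$ is straight and proper, then $\Sh(y)$ is affine.
\end{lem}
\begin{proof}
On $\Shb(y)$, iteration gives a modification between $\cE_\bullet$ and ${}^{\tau^m}\cE_\bullet$ of position $\leq y^m$. Comparing lengths, we see that the position equals $y^m$ exactly on $\Sh(y)$. The Pl\"ucker bundle of $\Fl$ pulls back to ${}^{\tau^m}\cL\otimes\cL^{-1}=\cL^{q^m-1}$. On the Schubert variety of $y^m$, the Pl\"ucker coordinate of the point $y^m$ is nonzero exactly on the open cell. It is an eigenvector for the Iwahori subgroup. Its character $\chi_m$ is the weight of the fibre at $y^m$, so it has size $O(m)$. Hence $\Sh(y)$ is the nonvanishing locus of a section of $\cL^{q^m-1}\otimes\cL(\chi_m)$, where $\chi\mapsto\cL(\chi)$ is a homomorphism from the character group of the torus to the Picard group. By Lemma \ref{lemAmple}, this bundle is ample for large $m$.
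\end{proof}

\begin{lem}\label{lemArtin}
Let $\cF$ be an $\F_p$-local system on a smooth affine variety $S$ of pure dimension $d$. Then $H^j_c(S,\cF)=0$ for $j<d$.
\end{lem}
\begin{proof}
This is well known; we recall the argument. Write $S=\bar S-H$, with $\bar S$ projective and $H$ a Cartier divisor. Extend $\cF\otimes\cO_S$ to a coherent sheaf $\cV$ without sections supported on $H$. For large $m$, the map $1-\mathrm{Frob}_p$ is surjective on the \'etale sheaf $\cV(-mH)$, and its kernel is the extension of $\cF$ by zero. It is also surjective on the finite-dimensional cohomology of $\cV(-mH)$. Hence $H^j_c(S,\cF)$ embeds in $\varprojlim_mH^j(\bar S,\cV(-mH))$. By Deligne's duality theorem \cite[Appendix]{Har}, this limit is dual to $H^{d-j}(S,\cF^\vee\otimes\Omega_S^d)=0$.
\end{proof}

\begin{prop}\label{propVan}
If $w$ is proper and involves every simple reflection, then $H^j_c(\Sh(w),\F_p)=0$ for $j<n$.
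\end{prop}
\begin{proof}
We use induction on $\ell(w)$ and a theorem of He and Nie \cite{HN}, \cite[\S2]{He}. It says that a sequence of steps $w\mapsto sws$, with $s$ simple and $\ell(sws)\leq\ell(w)$, leads to an element $uy$ of the following kind: $u$ lies in a finite standard parabolic subgroup $W_J$, and $y$ is straight, normalizes $W_J$, and is minimal in $W_Jy$.

Suppose $\ell(sws)=\ell(w)$ and $sws\neq w$. Then these two elements are $sw'$ and $w's$, with $\ell(w')=\ell(w)-1$. Partial Frobenius identifies $\Sh(s,w')$ with $\Sh(w',s)$ up to a universal homeomorphism, and likewise for $\Shb$. The convolution maps to $\Shb(sw')$ and $\Shb(w's)$ are proper and surjective. So this step affects neither the hypotheses nor the conclusion.

Suppose $w=sw's$ with $\ell(w')=\ell(w)-2$. Then $\Sh(w)$ is universally homeomorphic to $\Sh(w',s,s)$. The latter has a closed part which is a bundle of affine lines over $\Sh(w')$, and the complement is a $\Gm$-bundle over $\Sh(w's)$. With $\F_p$-coefficients, $\RG_c$ of the affine line is $0$, and $\RG_c(\Gm)=\F_p[-1]$. Hence $H^j_c(\Sh(w))=H^{j-1}_c(\Sh(w's))$. The element $w's<w$ satisfies the hypotheses, so induction applies.

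It remains to treat $w=uy$. Here $y\neq1$. So $y$ has infinite order, involves every simple reflection, and has $\ell(y)\geq n$. It is proper, since $y\leq w$. Let $S$ be the analogue of $\Sh(y)$ with parahoric level of type $J$, and let $\mathcal{P}\to S$ be the flag bundle of refinements to a full chain. Being in position $y$ defines an isomorphism between $\mathcal{P}$ and its Frobenius pullback. By Lang's theorem, $\mathcal{P}$ and this isomorphism become constant over a finite \'etale cover of $S$. Over that cover, $f:\Sh(uy)\to S$ becomes the product with the Deligne-Lusztig variety of $u$. So the sheaves $\mathrm{R}^bf_!\F_p$ are local systems. Taking $u=1$, we also see that $\Sh(y)\to S$ is finite, \'etale and surjective. By Lemma \ref{lemAffine}, $S$ is smooth and affine of dimension $\ell(y)$. Now apply Lemma \ref{lemArtin} and the Leray spectral sequence.
\end{proof}

\begin{cor}\label{corExt}
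Let $c\in H^i(\G(N),\F_p)$, $i\leq n-2$. There are a finite extension $L$ of $F\otimes k$ and a class $\tilde c\in H^i(\cM_L,\F_p)$ whose restriction to $Z_L$ is the pullback of $c$.
\end{cor}
\begin{proof}
By Proposition \ref{propVan}, $H^{i+1}_c(\cM_\infty-Z,\F_p)=0$. So $c$, viewed on $Z$ by Lemma \ref{lemZ}, extends to $\cM_\infty$. By Lemma \ref{lemProper} and proper base change, it extends to $\cM$ over an \'etale neighbourhood $X'$ of $\infty$. The restriction to $Z\times X'$ agrees with the pullback of $c$ on the fibre at $\infty$. By proper base change again, they agree after shrinking $X'$.
\end{proof}

\subsection{Monodromy at a finite place}

Fix a place $x\neq\infty$, a uniformizer $t$, and a point $\bar x\in X(k)$ over $x$. Let $O=k[\![\varpi]\!]$ be a finite extension of the completed local ring of $X\otimes k$ at $\bar x$. We write $\xi$ both for the resulting point of $X(O)$ and for the image of $t$ in $O$. We assume that $\xi=\eta^2$ with $\eta\in O$.

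Small shtukas with trivial norm form a Deligne-Mumford stack, locally of finite type over all of $X$; cf.\ \cite{AH}. Let $(B,\fm)$ be the universal deformation ring over $O$ of the trivial shtuka $(\cD\otimes k,1)$. Let $(\cE,\phi)$ be the universal object over $\Spec B$.

Consider an $O$-algebra $S$ with a nilpotent ideal $\mathfrak{a}\ni\varpi$, and a small shtuka over $S$ which is trivialized modulo $\mathfrak{a}$. A power of Frobenius kills $\mathfrak{a}$. So an iterate of $\phi$ identifies the shtuka canonically with the trivial one away from $x$. Therefore the maps $(B,\fm)\to(S,\mathfrak{a})$ correspond to the lattices
\begin{equation}\label{eqDef}
h\cdot(\cD_x\widehat\otimes S),\qquad h\in G(F_x\widehat\otimes S),\quad h\equiv1\bmod\mathfrak{a},\quad h^{-1}\cdot{}^\tau h\text{ small}.
\end{equation}
The group $K_x$ acts on these by left multiplication. Hence it acts on $B$ and on the completion of $\cE$ at $x$. Both actions are continuous, since over each $B/\fm^r$ the element $h$ has a pole of finite order. The completions of $(\cE,\phi)$ at all other places are canonically trivial.

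Over $B[1/\varpi]$ the map $\phi$ is invertible along $x$. So the $\phi$-invariant trivializations of norm one at $x$ form a pro-\'etale $K_x$-torsor. Let $Y$ be its finite quotient of level $N$. Over the trivial deformation $B\to O$, the scheme $Y$ has points $e_g\in Y(O[1/\varpi])$, indexed by $g\in K_x$.

\begin{lem}\label{lemMon}
There is a subset of $K_x$, independent of $N$ and $O$, which lies in no proper closed normal subgroup of $G(F_x)$, and such that $e_g$ and $e_1$ lie in the same connected component of $Y$ for all $g$ in this subset.
\end{lem}
\begin{proof}
Identify the factor of $\cD_x\widehat\otimes k$ at $\bar x$ with a standard hereditary order in $M_n(k[\![t]\!])$, so that $\tau^{\deg x}$ acts as the endomorphism $\sigma$ of \S\ref{SecLoc}. Put $S=k[z^{\pm1}][\![\varpi]\!]$. Let $\varphi$ be equal to $1+\Psi/(t-\xi)$ in the factor at $\bar x$, and to $1$ in the other factors. Here $\Psi$ is one of the blocks
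$$
\begin{pmatrix}0&\xi(1-z)\\0&0\end{pmatrix},\qquad
\begin{pmatrix}\xi(1-z)&\eta(1-z)\\t\eta(1-z^{-1})&\xi(1-z^{-1})\end{pmatrix},
$$
placed in two consecutive rows and the same columns. A direct computation shows that $\det\varphi=1$ and that $\Psi$ has rank $\leq1$ at $t=\xi$. So $\varphi$ is small. Also $\varphi\equiv1\bmod\varpi$. Modulo any power of $\varpi$, the product $h^{-1}=\varphi\cdot{}^\tau\varphi\cdot{}^{\tau^2}\varphi\cdots$ is finite and satisfies $h^{-1}\cdot{}^\tau h=\varphi$. By (\ref{eqDef}) we get a map $B\to S$, which is the trivial deformation at $z=1$.

Our torsor pulls back to the torsor of solutions of $g=\varphi\,\sigma(g)$ over $S[1/\varpi]$. Take its monodromy group at $z=1$, and let the required subset be the union of these groups over all $\Psi$. A connected cover with a rational point stays connected under finite extensions of $O[1/\varpi]$. So the subset does not depend on $O$, and it has the last property in the statement.

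At $t=0$ the two blocks of $\varphi$ are
$$
\begin{pmatrix}1&z-1\\0&1\end{pmatrix},\qquad\begin{pmatrix}z&*\\0&z^{-1}\end{pmatrix}.
$$
A connected finite \'etale cover of $\Spec k[z^{\pm1}]$ stays connected over $S[1/\varpi]$. If $x\notin R$, the first block gives a nontrivial Artin-Schreier cover. So our subset contains a noncentral element. If $x\in R$, the blocks of the second kind give the pullbacks of the Lang isogeny of $\bT$ along the simple coroots. These coroots generate the cocharacter lattice, so the images of the corresponding monodromy groups generate $\bT^\sigma$.

If $G(F_x)$ is isotropic, it is simple modulo its centre, and in either case we have found a noncentral element. Otherwise $G(F_x)$ is an extension of $\bT^\sigma$ by a pro-$p$ group. Its quotient by the closed normal subgroup generated by our subset is then pro-$p$. That quotient is trivial by Proposition \ref{propLoc}.
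\end{proof}

\begin{prop}\label{propAct}
$G(\A_f)$ acts trivially on $\tH^i$ for $i\leq n-2$.
\end{prop}
\begin{proof}
The representation is smooth, so it suffices to treat each $G(F_x)$. Take a class $c\in H^i(\G(N),\F_p)$, with $N$ large and containing $x$. Let $\tilde c$ and $L$ be as in Corollary \ref{corExt}, and choose $O$ with $L\subset O[1/\varpi]$. We will show that the subset of Lemma \ref{lemMon} fixes the image of $c$ in $\tH^i$. That is enough, because the kernel of the action of $G(F_x)$ is closed and normal.

Over $Y$ the shtuka $(\cE,\phi)$ has a level structure, and it is trivialized on the formal neighbourhood of $\infty$. Modifying it at $\infty$, we get compatible morphisms
$$
\Fl_\fs\times Y\longrightarrow\cM_L,\qquad\fs\text{ a simplex of }\cB.
$$
Let $\G(N)$ act on $\Fl$ through $G(F_\infty)$ and on $Y$ through $K_x$. Left multiplication by $\gamma\in\G(N)$ identifies the objects attached to a point and to its $\gamma$-translate. So this system of morphisms is $\G(N)$-invariant. We have $\RG(\Fl_\fs\times Y,\cO)=\cO(Y)$. Hence pulling back $\tilde c$ and applying $\F_p\to\cO$ gives a class
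$$
c_Y\in H^i(\G(N),\cO(Y)),
$$
which is fixed by the $p$-th power map of $\cO(Y)$. The points $e_g$ are fixed by $\G(N)$. At $e_g$ our morphisms give the inclusion of $Z$, composed with the change of level structure by $g$. Thus, with a suitable convention for the indexing, $e_g^*c_Y=gc\otimes1$.

Let $\theta:\tH^i\to\F_p$ be a linear form. The cohomology of the groups $\G(N')$ commutes with filtered colimits of coefficients. So for every smooth $\F_p[K_x\cap\overline{\G(N)}]$-module $M$ we get a natural map
$$
\theta_M:H^i(\G(N),M)\to\varinjlim_{N'}H^i(\G(N'),M)=\tH^i\otimes M\to M.
$$
We extend this to $M=\cO(Y)$. The finite $B[1/\varpi]$-algebra $\cO(Y)$ is generated by the coordinates of the universal level structure. The polynomials over $B$ of a suitable bounded degree in these coordinates form a finite $B$-module $B'$ with $B'[1/\varpi]=\cO(Y)$. The action of $K_x$ on each $B'/\fm^rB'$ is smooth. So we can define $\theta_{B'}$ by an inverse limit, and then $\theta_{\cO(Y)}$ by a direct limit. The $p$-th power map and the evaluations $e_g^*$ are additive, equivariant, and continuous on each $\varpi^{-a}B'$. Hence they commute with $\theta$.

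It follows that the function $f=\theta_{\cO(Y)}(c_Y)$ satisfies $f^p=f$ and $f(e_g)=\theta(gc)$. The first equation shows that $f$ is locally constant on $Y$. For $g$ as in Lemma \ref{lemMon} we conclude that $\theta(gc)=\theta(c)$. Since $\theta$ is arbitrary, $gc=c$ in $\tH^i$.
\end{proof}

\section{Quotients by congruence subgroups}

\begin{prop}\label{propComp}
$\tH^i=0$ for $1\leq i\leq n-2$.
\end{prop}
\begin{proof}
We have $\tH^0=\F_p$. By induction, assume that $\tH^j=0$ for $0<j<i$. For a finite set $S$ of places, $\infty\notin S$, put
$$
K^S=\prod_{x\notin S\cup\{\infty\}}K_x,\qquad G_S=K^S\times\prod_{x\in S}G(F_x),\qquad\G_S=G(F)\cap G_S.
$$
Let $\widetilde C$ be the direct limit of the cochain complexes of the $\G(N)\bs\cB$. It is a complex of smooth $G(\A_f)$-modules with cohomology $\tH^*$. Its terms are acyclic for compact open subgroups, since the stabilizers involved have order prime to $p$. Let $\cB_S$ be the product of the buildings at the places in $S$. Using the action of $G_S$ on $\cB_S$, we see that $\RG(G_S,\widetilde C)$ is the complex of $\G_S$-invariant cochains on $\cB\times\cB_S$. This computes $H^*(\G_S,\F_p)$. The hypercohomology spectral sequence and Proposition \ref{propAct} give an exact sequence
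$$
H^i(\G_S,\F_p)\longrightarrow\tH^i\xrightarrow{\ d_S\ }H^{i+1}(G_S,\F_p),
$$
compatible with restriction from larger sets $S$.

By Proposition \ref{propLoc}, inflation identifies $H^*(K^S,\F_p)$ with $H^*(G_S,\F_p)$. Hence every class in the image of $d_S$ is inflated from $K^{S'}$, for each $S'\supset S$. But a continuous class of positive degree on $K^S$ restricts to zero on the direct factor $K^{S'}$ when $S'$ is large. So $d_S=0$, and $H^i(\G_S,\F_p)\to\tH^i$ is onto for every $S$.

This map factors through $H^i(\G_\emptyset,\F_p)$. The space $H_i(\G_\emptyset,\F_p)$ is finite-dimensional, and $G(F)$ is the union of the $\G_S$. By Proposition \ref{propGlob}, this space maps to zero in $H_i(\G_S,\F_p)$ for some $S$. Dually, $H^i(\G_S,\F_p)\to H^i(\G_\emptyset,\F_p)$ is zero. Therefore $\tH^i=0$.
\end{proof}

\begin{thm}\label{thmMain}
Assume that $D$ satisfies (\ref{eqRam}). Let $\G'\subset\G$ be a congruence subgroup, and let $\overline{\G'}$ be its congruence completion.
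\begin{enumerate}
\item For every finite $p$-primary discrete $\overline{\G'}$-module $M$, the map
$$
H^i(\overline{\G'},M)\to H^i(\G',M)
$$
is bijective for $i\leq n-2$ and injective for $i=n-1$.
\item $H_i(\G'\bs\cB,\Z)\otimes\Z_p\cong H_i(\overline{\G'},\Z_p)$ for $i\leq n-2$.
\end{enumerate}
\end{thm}
\begin{proof}
The limit of the Hochschild-Serre spectral sequences for the subgroups $\G(N)\subset\G'$ is
$$
H^a(\overline{\G'},\varinjlim_NH^b(\G(N),M))\Rightarrow H^{a+b}(\G',M).
$$
For large $N$ the group $\G(N)$ acts trivially on $M$. By Proposition \ref{propComp} and d\'evissage, the rows $1\leq b\leq n-2$ vanish. This proves (1). The group $\G'$ preserves the types of vertices, and its stabilizers have order prime to $p$. So $\G'$ and $\G'\bs\cB$ have the same cohomology with coefficients in $\Z/p^m$. Now (2) follows from (1) by duality.
\end{proof}

\begin{rem}
The range in (1) is optimal. If the map were also bijective for $i=n-1$ and all $\G'$, then $\tH^i$ would vanish for all $i>0$. The group $\overline{\G}$ would then have finite $p$-cohomological dimension. But it contains elements of order $p$.
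\end{rem}

\begin{cor}\label{corMax}
Assume (\ref{eqRam}), and assume that $D_x$ is a division algebra for all $x\in R$, as is automatic for prime $n$. Let $0<i<n-1$.
\begin{enumerate}
\item With $a\in\F_q^\times$ acting through conjugation by $\mathrm{diag}(a,1,\dots,1)$,
$$
H^i(\G\bs\cB,\F_p)\cong H^i\Big(\prod_{x\notin R\cup\{\infty\}}\SL_n(\cO_x),\F_p\Big)^{\F_q^\times}.
$$
\item The dimension of this space is bounded in terms of $F$ and $n$ only.
\item There is a finite set $R_0$ of places of $X-\infty$, independent of $D$, such that $H^i(\G\bs\cB,\F_p)=0$ whenever $R\supset R_0$.
\end{enumerate}
\end{cor}
\begin{proof}
The group $\overline{\G}$ is an extension of $\F_q^\times$ by $\prod_{x\neq\infty}K_x$. For $x\in R$ we have $K_x=G(F_x)$, which is acyclic by Proposition \ref{propLoc}. So (1) follows from the theorem. Next apply the theorem to $\G\cap G(F)$, whose cohomology is finite-dimensional. It shows that $H^j(\SL_n(\cO_x),\F_p)$, $0<j<n-1$, is finite-dimensional for all $x\notin R\cup\{\infty\}$, and zero for almost all $x$. Using two algebras with disjoint sets $R$, we get the same for all $x\neq\infty$. Now (2) and (3) follow from the K\"unneth formula.
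\end{proof}

\begin{example}
Let $F=\F_q(T)$ and let $n$ be an odd prime. Suppose that $\#R>n$, that $R\supset R_0$, and that $R$ contains a place of degree divisible by $n$. Put $[m]_z=(z^m-1)\cdots(z-1)$. By Corollary \ref{corMax} and the formula for $\chi(\G\bs\cB)$ in \cite{Pap}, the complex $\G\bs\cB$ has the $\Z_p$-homology of a bouquet of
$$
\frac{q-1}{[n]_q}\prod_{x\in R}[n-1]_{q_x}-1
$$
spheres of dimension $n-1$.
\end{example}

\begin{rem}
If $n\neq p$, the complexes of this example can have arbitrarily large injectivity radius. Indeed, a noncentral $\gamma\in\G$ which moves a vertex by a bounded distance generates one of finitely many separable extensions of $F$. We exclude each of these by adding to $R$ a place which splits in it. The resulting complexes are Ramanujan \cite{LSV}, \cite{BaR}. When $q$ is a large power of $2$, their $(n-2)$-skeleta are cosystolic expanders \cite{EK}. By Corollary \ref{corMax} they are then coboundary expanders. For skeleta of Ramanujan complexes, such a conclusion was obtained in \cite{KKL} in dimension two, assuming Serre's conjecture. Bounded-degree coboundary expanders of every dimension are also constructed in \cite{OAI}.
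\end{rem}

\begin{rem}
We have not proved Theorem \ref{thmMain} when (\ref{eqRam}) fails. In particular, the algebras with two ramified places considered at the end of \cite{Pap} are not covered. Propositions \ref{propLoc} and \ref{propGlob} hold for every $D$, but $\cM$ is then no longer proper. What is missing is Corollary \ref{corExt}, for which the compactifications of \cite{NV} may be useful.
\end{rem}

\end{document}
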